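\documentclass[runningheads,a4paper]{llncs}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.4in]{geometry}
\newcommand{\cost}{\mathrm{cost}}

\begin{document}
\mainmatter
\title{Approximating the $k$-Set Packing Problem beyond Local Improvements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study the $k$-Set Packing problem for fixed $k\ge 3$. Local improvements give the approximation ratio $\frac{k+1}{3}+\epsilon$, as shown by Cygan \cite{Cygan} and by F\"urer and Yu \cite{FY}. Hajiaghayi and Mittal \cite{HM} recently obtained $\frac k4+O(\sqrt k)$, which is better for large $k$.

We improve both bounds with deterministic polynomial-time algorithms. First, there is a very small absolute constant $\delta>0$ such that the ratio $\frac{k+1}{3+\delta}$ is achievable for every $k\ge3$. In particular, 3-Dimensional Matching can be approximated within a factor below $\frac43$. Second, we achieve the ratio $\frac k4+2\ln k+5$, whose leading term is known to be optimal unless $NP\subseteq BPP$. For weighted instances the same method gives $\frac k4+\sqrt k+4$, where the best previous bound was $\frac k4+O(\frac{k\log\log k}{\log k})$.
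\end{abstract}

\section{Introduction}

An instance of the $k$-Set Packing problem is a collection $\mathcal S$ of $n$ sets with at most $k$ elements each. A packing is a subcollection of pairwise disjoint sets, and the goal is to find a largest one. The case $k=3$ contains 3-Dimensional Matching. For a long time the best algorithms were based on local improvements, which exchange some sets of the current packing for a larger number of new sets. Improvements of constant size give the ratio $\frac k2+\epsilon$ \cite{HS}. Improvements of size $O(\log n)$ give $\frac{k+2}{3}$ \cite{Hall} and $\frac{k+1}3+\epsilon$ \cite{CGM} in quasi-polynomial time. Color coding made these two bounds polynomial, the first in \cite{SW} and the second in \cite{Cygan,FY}. F\"urer and Yu \cite{FY} also showed that $\frac{k+1}{3}$ is a barrier for improvements of size up to $O(n^{1/5})$.

For large $k$, this barrier was recently passed by rounding linear programs. Hajiaghayi and Mittal \cite{HM} obtained the ratio $\frac k4+O(\sqrt k)$, and $\frac k4+O(\frac{k\log\log k}{\log k})$ for weighted instances. Hu et al.\ \cite{Hu} obtained $(\frac14+\epsilon)k+O_\epsilon(1)$ for weighted instances. Both papers show that the constant $\frac14$ is optimal under standard complexity assumptions. For small $k$, the ratio $\frac{k+1}{3}+\epsilon$ has to our knowledge remained the best.

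In this paper, we pass $\frac{k+1}{3}$ for every $k\geq 3$ (Theorem \ref{thm:small}). We show that if a local optimum is nearly as bad as its guarantee, then few sets of an optimal packing share two elements with one of its sets. We can therefore forbid all pairs of elements that it uses, and search again. The average of many local optima found in this way is a fractional packing in which every pair has a small load. Such a fractional packing can be rounded almost without loss. We give a greedy rounding which even gains, because the optimum is larger than the fractional value.

We also reduce the additive term for large $k$ from $O(\sqrt k)$ to $2\ln k+5$ (Theorem \ref{thm:log}), and in the weighted case to $\sqrt k+4$ (Theorem \ref{thm:weighted}). Both bounds hold for independent sets in graphs without an induced $K_{1,k+1}$. Here we use the framework of \cite{HM}: a neighborhood relaxation, a quadratic potential of Motzkin--Straus type \cite{MS} with a penalty term, and an alternation of coordinate ascent with the selection of small independent sets. In \cite{HM} such a set is found by a descent argument, and a fixed penalty of strength about $\sqrt k$ balances two losses. Our new tool is Lemma \ref{lem:cheap}, which needs its main hypothesis only on average and allows arbitrary weights. It lets us start with no penalty and change the scale of the potential gradually.

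All our algorithms run in polynomial time for fixed $k$, but the degree of the polynomial depends on $k$. The set packing algorithms of \cite{HM} have a degree independent of $k$.

{\bf Related works.} The problem is APX-hard for $k\ge3$ \cite{Kann}. Before \cite{HM,Hu}, lower bounds on the ratio included $\Omega(\frac{k}{\log k})$ \cite{HSS} and $\frac{k}{12+\epsilon}$ \cite{LST}. Chan and Lau \cite{CL} gave relaxations with integrality gap at most $\frac{k+1}2$. In the weighted case, Berman \cite{Berman} obtained $\frac{k+1}2+\epsilon$, Taziki and Zenklusen \cite{TZ} obtained about $0.423k$, and $\frac32+\epsilon$ is known for $k=3$ \cite{WYY}. The nearly lossless rounding of fractional packings with small pair loads goes back to the nibble method, see Frankl and R\"odl \cite{FR} and Kahn \cite{Kahn}. The algorithm of \cite{Hu} also lowers a parameter of its potential while rounding.

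Section 2 collects the known results that we use. Section 3 refines the analysis of local improvements and introduces the greedy rounding. Section 4 proves the lemma on small independent sets. Section 5 contains the algorithms and the main results, and Section 6 lists open questions. Running times are treated in the appendix.

\section{Preliminaries}

\subsection{Local improvements}

We assume $n\ge 2$. After adding private elements, every set has exactly $k$ elements. We write $\nu$ for the size of a largest packing. For a vector $p$ we write $p(S)=\sum_{v\in S}p_v$, and $|p|$ for the sum of all coordinates.

Let $A$ be a packing. A packing $X$ with $X\cap A=\emptyset$ is an {\it improving set} if it intersects fewer than $|X|$ sets of $A$. Its {\it pathwidth} is that of the bipartite intersection graph between $X$ and these sets of $A$. We use two results of Cygan.

\begin{theorem}[{\cite[Section 3.2]{Cygan}}]\label{thm:search}
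If there is an improving set of size at most $r$ and pathwidth at most $c$, then an improving set can be found deterministically in time $2^{O(rk)}n^{O(c)}$.
\end{theorem}

\begin{lemma}[{\cite[Section 3.3]{Cygan}}]\label{lem:tree}
Let $M$ be a loopless multigraph on $n'$ vertices with minimum degree at least 3, and let $\gamma\ge1$. Suppose that every edge $e$ has a label $w_e$, which is a set of at most $\gamma$ symbols, and that every symbol occurs in at most $\gamma$ labels. Then $M$ contains a rooted tree $T_0$ and two further edges $e_1,e_2$ with all endpoints in $T_0$, such that:
\begin{enumerate}
\item $T_0$ has at most $4(\log_{3/2}n'+2)$ vertices and at most 4 leaves;
\item the depths of two edges of $T_0$ with intersecting labels differ by at most $\beta=\lceil\log_{3/2}(12\gamma^2)\rceil$.
\end{enumerate}
\end{lemma}

\subsection{The neighborhood relaxation}

In the {\it conflict graph} of $\mathcal S$, two sets are adjacent if they intersect. Packings are the independent sets of this graph, and the graph has no induced $K_{1,k+1}$. Let $G$ be any graph with this property, with vertex set $V$ of size $n$. We write $N[Z]$ for the closed neighborhood of $Z$, and $u\sim v$ if $u\in N[v]$. Thus $v\sim v$. Sums over $u\sim v$ range over ordered pairs. An independent subset of $N[Z]$ has at most $k|Z|$ vertices.

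\begin{definition}[cf.\ \cite{HM}]
A vector $x\in[0,1]^V$ is {\bf $L$-consistent} if for every $Z\subseteq V$ with $|Z|\le L$, there is a random independent subset of $N[Z]$ which contains each $v\in N[Z]$ with probability $x_v$.
\end{definition}

The indicator vector of an independent set is $L$-consistent. For $L\geq 1$, every $L$-consistent vector satisfies $x(N[v])\le k$. We can maximize a linear function over these vectors by a linear program of size $n^{O(kL)}$. We also need a weighted form of the Caro--Wei bound.

\begin{lemma}\label{lem:turan}
Given $W\subseteq V$ and $p\in\mathbb Q_{>0}^W$, one can find in polynomial time an independent subset of $W$ of size at least $2p(W)-\sum_{u\sim v}p_up_v$.
\end{lemma}

\begin{proof}
Let $d_v=p(N[v]\cap W)$. Repeatedly select a vertex whose remaining closed neighborhood has the smallest $p$-mass, and delete that neighborhood. The vertices deleted in one step have $\sum p_u/d_u\le1$. Hence at least $\sum_v p_v/d_v\ge\sum_vp_v(2-d_v)$ vertices are selected. \qed
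\end{proof}

\section{Local Improvements and Pairs of Elements}

\subsection{Overlaps with a local optimum}

We say that a set {\it overlaps} a packing $A$ if it shares at least two elements with some set of $A$. Given $\delta>0$ and a subcollection of $\mathcal S$, {\bf Algorithm LI} applies Theorem \ref{thm:search} until there is no improving set of size at most $c\log_2 n$ and pathwidth at most $c$. Here $c=c(k,\delta)$ is a sufficiently large constant. The following lemma adds the term $|O^*|$ to the known guarantee. Its proof follows the peeling analysis of \cite{CGM,Cygan,FY}.

\begin{lemma}\label{lem:overlap}
Let $A$ be the output of Algorithm LI, let $O$ be any packing in its input, and let $O^*$ consist of the sets of $O$ that overlap $A$. Then
\[3|O|+|O^*|\le(k+1+\delta)|A|.\]
\end{lemma}

\begin{proof}
A set in $A\cap O$ meets no other set of $A\cup O$ and contributes $4\le k+1$ to the left side. So we may assume $A\cap O=\emptyset$. Let $H$ be the bipartite intersection graph between $A$ and $O$. Its degrees are at most $k$. If $j_a$ sets of $O$ share at least two elements with $a\in A$, then $\deg a\le k-j_a$ and $j_a\le\lfloor k/2\rfloor\le k-2$. Hence $\max(\deg a,2)\le k-j_a$. As $\sum_a j_a\ge|O^*|$, it suffices to prove
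\begin{equation}\label{eq:deg}
3|O|\le\sum_{a\in A}\big(\max(\deg a,2)+1\big)+\delta|A|.
\end{equation}
Put $\eta=\delta/3$, $h=\lceil1/\eta\rceil$ and $\tau=k^{2h+2}$.

{\bf Peeling.} Let $H_0=H$, and let $A_i$ and $O_i$ be the two sides of $H_i$. If at most $\eta|A|$ vertices of $O_i$ have degree 1 in $H_i$, we stop. Otherwise we delete these vertices and their neighbors to obtain $H_{i+1}$. We claim for $i\le h$ that no vertex of $O_i$ is isolated in $H_i$, and that no two degree-1 vertices of $O_i$ have the same neighbor.

Suppose that this holds before round $i$. Then every deleted $a\in A$ has a unique partner $o(a)$ which was deleted with it, and the other neighbors of $o(a)$ were deleted in earlier rounds. For $X\subseteq O_i$, let $\hat X$ be the smallest superset of $X$ which contains $o(a)$ whenever it contains a neighbor of a deleted vertex $a\in A$. The deleted neighbors of $\hat X$ correspond bijectively to $\hat X\setminus X$, so
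\begin{equation}\label{eq:closure}
|\hat X|-|N_H(\hat X)|=|X|-|N_{H_i}(X)|.
\end{equation}
The operation $X\mapsto\hat X$ commutes with unions. For $X=\{o\}$, all of $N_H[\hat X]$ lies within distance $2h+1$ of $o$, and a ball of this radius has at most $\tau$ vertices. A violation of the claim in $H_i$ gives a set $X$ with $|N_{H_i}(X)|<|X|\le2$. By (\ref{eq:closure}), $\hat X$ is then an improving set of size and pathwidth at most $2\tau$, which is impossible. This proves the claim. Each round deletes more than $\eta|A|$ vertices of $A$, so the peeling stops at some $i\le h$. We fix this $i$.

{\bf Vertices of degree 2.} Let $M$ be the multigraph on $A_i$ whose edges are the vertices of $O_i$ of degree 2 in $H_i$. We show that $M$ has at most $|A_i|+\eta|A|$ edges. Suppose not. As long as possible, delete a vertex of degree at most 1, or a component which is a cycle, or a path of $h$ vertices of degree 2. Only the last operation can decrease the number of edges minus the number of vertices. It does so by at most 1, and it occurs at most $\eta|A|$ times. So a nonempty multigraph remains. Suppressing its vertices of degree 2 gives a multigraph $M'$ of minimum degree at least 3, possibly with loops. Each edge $e$ of $M'$ stands for a set $X_e\subseteq O_i$ of at most $h$ edges of $M$.

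Let $M''$ be the bipartite double cover of $M'$, in which a loop lifts to two parallel edges. It is loopless and has minimum degree at least 3. Give both lifts of $e$ the label $N_H[\hat X_e]$. A label has at most $h\tau$ symbols, and a symbol occurs in at most $2\tau$ labels. Apply Lemma \ref{lem:tree} with $\gamma=2h\tau$, and let $Q$ be the projection of $T_0+e_1+e_2$ to $M'$. The connected multigraph $Q$ has more edges than vertices. Otherwise every component of its preimage would have at most one cycle, and could not contain $T_0+e_1+e_2$. Let $X$ be the union of the sets $X_e$ over the edges of $Q$. Then $|N_{H_i}(X)|<|X|$, so $\hat X$ is an improving set of size $O(\log n)$.

Let the $j$-th bag be the union of the labels of $e_1$, $e_2$ and the edges of $T_0$ with depth in $[j,j+\beta]$. Every edge of $H$ incident to $\hat X$ lies inside one of these labels. By property 2 of Lemma \ref{lem:tree}, the bags containing a given vertex are consecutive. As $T_0$ has at most 4 edges of each depth, a bag has at most $(4\beta+6)\gamma$ vertices. Thus $\hat X$ has constant pathwidth, a contradiction for large enough $c$.

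{\bf Counting.} Let $b_1$ and $b_2$ be the numbers of vertices of $O_i$ with degree 1 and 2 in $H_i$. Then
\[3|O_i|\le|E(H_i)|+2b_1+b_2\le\sum_{a\in A_i}(\deg a+1)+3\eta|A|.\]
Each deleted pair $a,o(a)$ contributes 3 to the left side of (\ref{eq:deg}) and at least 3 to the right side. This proves (\ref{eq:deg}). \qed
\end{proof}

\subsection{A greedy rounding which gains}

In this subsection we fix
\[\epsilon=\frac1{1000k},\qquad\alpha=\frac1{4k},\qquad K=\frac{8k}{\epsilon},\qquad\varphi(\ell)=\frac{\max(\ell-1,0)^2}{2\epsilon}.\]
Let $W\subseteq\mathcal S$ and $p\in\mathbb R_{\ge0}^W$. The {\it load} of an element $e$ is $\ell_e=\sum_{v\ni e}p_v$, and the load of a pair $f$ of distinct elements is $y_f=\sum_{v\supseteq f}p_v$. We call $p$ a {\it fractional packing} if all $\ell_e\le1$, and write $\nu^*(W)$ for the largest value $|p|$ of a fractional packing. Define
\[F(p)=|p|-\sum_e\varphi(\ell_e)-K\sum_fy_f^{1+\alpha},\qquad\Phi(W)=\max_{p\in\mathbb R_{\ge0}^W}F(p).\]
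The function $F$ is concave, the maximum is attained, and $\Phi(\emptyset)=0$.

\begin{lemma}\label{lem:step}
If $W\ne\emptyset$, then $\Phi(W)\le(1+\epsilon)\nu^*(W)$, and some $t\in W$ satisfies
\[\Phi(W)-\Phi(W\setminus N[t])\le\frac{1+\epsilon}2+\frac{\Phi(W)}{2\nu^*(W)}.\]
\end{lemma}

\begin{proof}
Let $p$ be a maximizer and $z_e=\varphi'(\ell_e)$. Whenever $p_v>0$, stationarity gives
\begin{equation}\label{eq:kkt}
1=\sum_{e\in v}z_e+(1+\alpha)K\sum_{f\subseteq v}y_f^\alpha.
\end{equation}
Hence $z_e\le1$ and $\ell_e\le1+\epsilon$ for all $e$. It follows that $\Phi(W)\le|p|\le(1+\epsilon)\nu^*(W)$. Put $R=K\sum_fy_f^{1+\alpha}$ and $Y=\sum_e(z_e\ell_e-\varphi(\ell_e))$. The terms of $Y$ are nonnegative by convexity. Multiplying (\ref{eq:kkt}) by $p_v$ and summing gives $|p|=\sum_ez_e\ell_e+(1+\alpha)R$. Therefore
\begin{equation}\label{eq:YR}
\Phi(W)=Y+\alpha R\ge Y,\qquad|p|\ge Y+R.
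\end{equation}

Fix $t\in W$, and let $\bar\ell_e$ and $\bar y_f$ be the loads contributed by the sets in $N[t]$. By (\ref{eq:kkt}), setting $p$ to zero on $N[t]$ decreases $F$ by
\begin{align*}
\Delta_t={}&\sum_e\big[\varphi(\ell_e-\bar\ell_e)-\varphi(\ell_e)+z_e\bar\ell_e\big]\\
&+K\sum_f\big[(y_f-\bar y_f)^{1+\alpha}-y_f^{1+\alpha}+(1+\alpha)y_f^\alpha\bar y_f\big].
\end{align*}
For $e\in t$, the first bracket equals $z_e\ell_e-\varphi(\ell_e)$. For $e\notin t$, we have $\bar\ell_e\le\sum_{e'\in t}y_{\{e,e'\}}$, and the bracket is at most
\[\frac{\bar\ell_e^{\,2}}{2\epsilon}\le\frac k{2\epsilon}\sum_{e'\in t}y_{\{e,e'\}}^2.\]
The second bracket is at most $\alpha y_f^\alpha\bar y_f$, because $(y_f-\bar y_f)^{1+\alpha}\le y_f^\alpha(y_f-\bar y_f)$.

Let $q$ be a fractional packing of $W$ with $|q|=\nu^*(W)$. Multiply these bounds by $q_t$ and sum over $t$. Every element has $q$-load at most 1. Moreover $q(N[v])\le k$ for all $v\in W$, so $\sum_tq_t\bar y_f\le ky_f$. Using $y_f\le2$ and (\ref{eq:YR}), we obtain
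\[\sum_tq_t\Delta_t\le Y+\frac k\epsilon\sum_fy_f^2+\alpha kR\le Y+\frac R4+\frac R4\le\frac{\Phi(W)+|p|}2.\]
Dividing by $|q|$ shows that some $\Delta_t$ is at most the claimed bound. Finally, $\Phi(W\setminus N[t])\ge\Phi(W)-\Delta_t$. \qed
\end{proof}

{\bf Algorithm GR} (greedy rounding) starts with $W=\mathcal S$. While $W\neq\emptyset$, it selects a set $t\in W$ which maximizes $\Phi(W\setminus N[t])$ up to an additive error $\epsilon$, and removes $N[t]$ from $W$.

\begin{lemma}\label{lem:greedy}
Algorithm GR returns a packing of size at least $\min\{\frac45\nu,\ \Phi(\mathcal S)+3\epsilon\nu\}$.
\end{lemma}

\begin{proof}
Let $I$ be the size of the output, and suppose $I\le\frac45\nu$. By Lemma \ref{lem:step}, every step decreases $\Phi$ by at most $1+2\epsilon$. Hence $\Phi(W)\le(1+2\epsilon)\frac45\nu$ at all times.

After $j<\frac\nu{10k}$ steps, at least $\nu-kj>\frac9{10}\nu$ sets of an optimal packing are still in $W$. So another step follows, and by Lemma \ref{lem:step} it decreases $\Phi$ by at most
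\[\frac{1+\epsilon}2+\frac49(1+2\epsilon)+\epsilon\le1+2\epsilon-\frac1{20}.\]
There are at least $\frac\nu{10k}$ such steps. Summing over all steps gives $\Phi(\mathcal S)\le(1+2\epsilon)I-\frac\nu{200k}\le I+2\epsilon\nu-5\epsilon\nu$. \qed
\end{proof}

\section{Cheap Independent Sets}

In this section $G$ is a graph without an induced $K_{1,k+1}$ and $W$ is a nonempty set of vertices. All neighborhoods are taken inside $W$. We are given $p\in\mathbb R_{>0}^W$ and numbers $b_v\ge d_v$, where $d_v=p(N[v])$. For $S\subseteq W$, let
\[e(S)=\sum_{u,v\in S,\ u\sim v}p_up_v,\qquad\cost(S)=e(S)+\sum_{v\in S}p_v(b_v-d_v).\]
In Section 5, $\cost(S)$ will bound the decrease of a potential when $S$ is deleted, and $g_v$ below will be the decrease that we accept in return for selecting $v$.

\begin{lemma}\label{lem:cheap}
Let $s>1$, $0<\gamma\le1$ and $L=k^{\lceil8/\gamma^2\rceil}$. Let $x$ be $L$-consistent, and assume $4sp_v\le b_vx_v$ for all $v\in W$. If $g\in\mathbb R_{\ge0}^W$ satisfies
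\begin{equation}\label{eq:hyp}
\sum_vp_vg_v\ge\Big(\frac{s}{4(s-1)}+\gamma\Big)\sum_vp_vb_v^2,
\end{equation}
then there is a nonempty independent set $T\subseteq W$ with $|T|\le L$ and $\cost(N[T])<g(T)$.
\end{lemma}

The proof bounds the cost by a linear function. If no $T$ is cheap, then every such bound yields a better one, and this cannot go on forever.

\begin{proof}
Suppose that $\cost(N[T])\ge g(T)$ for all independent $T\subseteq W$ with $|T|\le L$. Call $S\subseteq W$ {\it $j$-local} if $S\subseteq N[Z]$ for some $Z\subseteq W$ with $|Z|\le j$. Call $\theta\in\mathbb R^W$ {\it $j$-valid} if $0\le\theta_v\le2b_v$ for all $v$, and
\[\cost(S)\le\sum_{v\in S}p_v\theta_v\qquad\text{for every $j$-local }S.\]
The $j$-valid vectors form a convex set. It contains $b$, because $e(S)\le\sum_{v\in S}p_vd_v$. Put
\[B=\sum_vp_vb_v^2,\qquad J(\theta)=\sum_vp_v\int_0^{\theta_v}\max(\xi,b_v/4)\,d\xi.\]
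We show that if $kj\le L$ and $\theta$ is $kj$-valid, then some $j$-valid $\theta''$ has $J(\theta'')\le J(\theta)-\gamma^2B/8$. Starting from $\theta=b$, we can apply this $\lceil8/\gamma^2\rceil$ times. As $J(b)<B$ and $J\geq 0$ on valid vectors, this is a contradiction.

{\bf A new linear bound.} Let $\tilde\theta_v=\max(\theta_v,b_v/4)$ and $\sigma_t=\sum_{u\in N[t]}p_u\tilde\theta_u$. Fix a $j$-local set $S$. Draw an independent subset of $S$ with marginals $x$, and keep each of its vertices $t$ with probability $sp_t/(\tilde\theta_tx_t)\le1$. The resulting set $T$ contains $t\in S$ with probability $sp_t/\tilde\theta_t$. We always have $|T|\le kj$, so $N[T]$ is $kj$-local and
\[g(T)\le\cost(N[T])\le\sum_{u\in S}p_u\theta_u+\sum_{t\in T}\Big(\sigma_t-\sum_{u\in N[t]\cap S}p_u\tilde\theta_u\Big).\]
Taking expectations and dividing by $s$ gives
\[\sum_{t,u\in S,\ t\sim u}p_tp_u\frac{\tilde\theta_u}{\tilde\theta_t}\le\sum_{t\in S}p_t\Big(\frac{\sigma_t-g_t}{\tilde\theta_t}+\frac{\theta_t}s\Big).\]
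The left side is at least $e(S)$, since $\tilde\theta_u/\tilde\theta_t+\tilde\theta_t/\tilde\theta_u\ge2$. Hence $\cost(S)\le\sum_{t\in S}p_t\theta^*_t$ for every $j$-local $S$, where
\[\theta_t^*=\frac{\sigma_t-g_t}{\tilde\theta_t}+\frac{\theta_t}s+b_t-d_t.\]
Taking $S=\{t\}$ shows $\theta^*_t\ge0$. Removing a vertex $v$ from a set decreases its cost by at most $p_v(2d_v+b_v-d_v)\le2p_vb_v$. Therefore $\theta'=\min(\theta^*,2b)$, taken coordinatewise, is $j$-valid.

{\bf The new bound is better.} By symmetry of adjacency, $\sum_tp_t\sigma_t=\sum_up_u\tilde\theta_ud_u$. Hence
\[\sum_vp_v\tilde\theta_v(\theta_v'-\theta_v)\le\sum_vp_v\tilde\theta_v(\theta_v^*-\theta_v)=\sum_vp_v\Big[\tilde\theta_v\Big(b_v-\frac{s-1}s\theta_v\Big)-g_v\Big].\]
We have $\tilde\theta_v(b_v-\frac{s-1}s\theta_v)\le\frac s{4(s-1)}b_v^2$. For $\tilde\theta_v=\theta_v$, the right side is the maximum of a quadratic in $\theta_v$. For $\tilde\theta_v=b_v/4$, the left side is at most $b_v^2/4$. By (\ref{eq:hyp}), we conclude that $\sum_vp_v\tilde\theta_v(\theta'_v-\theta_v)\le-\gamma B$.

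Let $\theta''=\theta+\frac\gamma4(\theta'-\theta)$, which is $j$-valid. The partial derivative of $J$ is $p_v\tilde\theta_v$, and $\tilde\theta_v$ is a 1-Lipschitz function of $\theta_v$. Since $|\theta_v'-\theta_v|\le2b_v$,
\[J(\theta'')\le J(\theta)-\frac{\gamma^2}4B+\frac12\cdot\frac{\gamma^2}{16}\cdot4B=J(\theta)-\frac{\gamma^2}8B,\]
as required. \qed
\end{proof}

\section{The Algorithms and Main Results}

\subsection{A ratio below $\frac{k+1}3$}

Let $\epsilon,\alpha,K$ be as in Section 3.2, and put
\[m=(8k^3/\epsilon^2)^{4k},\qquad\delta_k=4^{-m}\epsilon.\]
{\bf Algorithm FP} (forbidden pairs) starts with $\mathcal S_1=\mathcal S$. For $i=1,\dots,m$, it runs Algorithm LI with parameter $\delta_k$ on $\mathcal S_i$ to obtain a packing $A_i$. It then forms $\mathcal S_{i+1}$ by deleting from $\mathcal S_i$ all sets that overlap $A_i$. Finally it runs Algorithm GR on $\mathcal S$, and returns the largest of the $m+1$ packings.

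\begin{theorem}\label{thm:small}
For every $k\ge3$, Algorithm FP is a deterministic polynomial-time algorithm for the $k$-Set Packing problem with approximation ratio $\frac{k+1}{3+\delta_k}$.
\end{theorem}

\begin{proof}
Write $\delta=\delta_k$. We may assume $(k+1)|A_i|\le(3+\delta)\nu$ for all $i$. Let $O$ be an optimal packing, and let $\lambda_i=|O\setminus\mathcal S_i|$. Lemma \ref{lem:overlap}, applied to $A_i$ and $O\cap\mathcal S_i$, gives
\begin{equation}\label{eq:rec}
3(\nu-\lambda_i)+(\lambda_{i+1}-\lambda_i)\le(k+1)|A_i|+\delta\nu\le(3+2\delta)\nu.
\end{equation}
Thus $\lambda_{i+1}\le4\lambda_i+2\delta\nu$. As $\lambda_1=0$, we get $3\lambda_i\le2\delta\nu(4^{i-1}-1)$. The first inequality of (\ref{eq:rec}) now shows
\[(k+1)|A_i|\ge3\nu-3\lambda_i-\delta\nu\ge(3-4^m\delta)\nu=(3-\epsilon)\nu.\]

Let $p$ be the average of the indicator vectors of $A_1,\dots,A_m$. It is a fractional packing. A pair of elements is contained in a set of at most one $A_i$, so $y_f\le1/m$ for every pair $f$. Consequently $K\sum_fy_f^{1+\alpha}\le Km^{-\alpha}k^2|p|=\epsilon|p|$, and
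\[\Phi(\mathcal S)\ge F(p)\ge(1-\epsilon)\frac{3-\epsilon}{k+1}\nu\ge\Big(\frac3{k+1}-\epsilon\Big)\nu.\]
By Lemma \ref{lem:greedy}, Algorithm GR finds at least $\min\{\frac45,\frac3{k+1}+2\epsilon\}\nu\ge\frac{3+\delta}{k+1}\nu$ sets. \qed
\end{proof}

\subsection{A logarithmic additive term}

Let $G$ have no induced $K_{1,k+1}$, let $\nu$ be its independence number, and assume $k\ge9$. Put $\gamma=\frac1{40k}$, and let $L$ be as in Lemma \ref{lem:cheap}. For $0\le\zeta\le2$ and integers $D\ge8$, define
\[f(\zeta)=2\zeta-\max(\zeta-1,0)^2,\qquad\rho_D=\frac D4+3+2\sum_{j=1}^{D-6}\frac1j.\]
Note that $\rho_8=8$ and $\rho_D-\rho_{D-1}=\frac{D+2}{4(D-6)}$.

{\bf Algorithm DS} (decreasing scale) computes an $L$-consistent $x$ which maximizes $|x|$. It maintains an independent set $A$, a set $W$ disjoint from $N[A]$, an integer scale $D$, and values $\zeta_v\in\{\gamma,2\gamma,\dots,2\}$ for $v\in W$. With $p_v=x_v\zeta_v/D$, its potentials are
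\[\Psi=\frac1D\sum_{v\in W}x_vf(\zeta_v)-\sum_{u,v\in W,\ u\sim v}p_up_v,\qquad\Pi=|A|+\frac{D\Psi}{\rho_D}.\]
Initially $A=\emptyset$, $W=\{v:x_v\ge\frac1{k^2n}\}$, $D=k$ and $\zeta_v=1$. While $W\ne\emptyset$ and $D\ge9$, the algorithm makes one of the following moves.
\begin{enumerate}
\item Change one $\zeta_v$ by $\pm\gamma$ within $[0,2]$, if this increases $D\Psi$ by at least $\gamma^2x_v$. If $\zeta_v$ becomes 0, remove $v$ from $W$.
\item Add a nonempty independent set $T\subseteq W$ with $|T|\le L$ to $A$ and remove $N[T]$ from $W$, if this does not decrease $\Pi$.
\item Decrease $D$ by 1 and keep $\zeta$, if this does not decrease $\Pi$.
\end{enumerate}
At the end, it adds to $A$ the independent subset of $W$ given by Lemma \ref{lem:turan}.

\begin{lemma}\label{lem:move}
If $W\ne\emptyset$ and $9\le D\le k$, then one of the three moves is available.
\end{lemma}

\begin{proof}
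Assume that moves 1 and 2 are not available. Let $d_v=p(N[v]\cap W)$, and define
\[\bar d_v=\frac{f'(\zeta_v)}2,\qquad\bar b_v=\frac{f(\zeta_v)}{\zeta_v}-\bar d_v.\]
For $\zeta_v\le1$, both numbers equal 1. For $\zeta_v>1$, we have $\bar d_v=2-\zeta_v$ and $\bar b_v=2-1/\zeta_v$, and then $1+\bar b_v-\bar d_v-\bar b_v^2=(\zeta_v-1)^3/\zeta_v^2$. So in all cases
\begin{equation}\label{eq:point}
0\le\bar d_v\le1\le\bar b_v\le\tfrac32,\qquad\bar b_v\ge\tfrac23\zeta_v,\qquad\bar b_v^2\le1+\bar b_v-\bar d_v.
\end{equation}

Changing $\zeta_v$ by $\xi=\pm\gamma$ increases $D\Psi$ by
\[x_v\big(f(\zeta_v+\xi)-f(\zeta_v)-2\xi d_v\big)-\frac{x_v^2\gamma^2}D\ \ge\ x_v\big(2\xi(\bar d_v-d_v)-2\gamma^2\big).\]
The choice $\xi=-\gamma$ is always allowed. The choice $\xi=\gamma$ is allowed unless $\zeta_v=2$, in which case $\bar d_v=0\le d_v$. Since move 1 is not available,
\begin{equation}\label{eq:stat}
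|d_v-\bar d_v|\le\tfrac32\gamma\qquad\text{for all }v\in W.
\end{equation}

Deleting a set $S$ from $W$ decreases $\Psi$ by $e(S)+\sum_{v\in S}p_v(f(\zeta_v)/\zeta_v-2d_v)$. By (\ref{eq:stat}), this is at most $\cost(S)$ for $b_v=\bar b_v+2\gamma$, and $b_v\ge d_v$. For $s=D/6$, we have $4sp_v=\frac23\zeta_vx_v\le b_vx_v$. With $g_v=\rho_D/D$, a set $T$ as in Lemma \ref{lem:cheap} would allow move 2. Hence (\ref{eq:hyp}) fails. Put
\[P=p(W),\qquad\kappa=\frac1P\sum_vp_v\bar b_v^2\in[1,\tfrac94].\]
As $b_v\le(1+2\gamma)\bar b_v$, the failure of (\ref{eq:hyp}) implies
\begin{equation}\label{eq:kappa}
\rho_D\le\frac{D^2}{4(D-6)}(1+4\gamma)(1+2\gamma)^2\kappa.
\end{equation}

Let $E=\sum_vp_vd_v$ and $\bar\Psi=\sum_vp_v\bar b_v\ge P$. By (\ref{eq:point}),
\[\kappa\sum_vp_v\bar d_v\le\sum_vp_v\bar d_v+(\kappa-1)P=\sum_vp_v(\bar d_v+\bar b_v^2-1)\le\bar\Psi.\]
With (\ref{eq:stat}), this gives $\kappa E\le(1+4\gamma)\bar\Psi$. Also $\Psi=\sum_vp_v(f(\zeta_v)/\zeta_v-d_v)\ge(1-2\gamma)\bar\Psi>0$. The accumulated error factor satisfies
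\[\frac{(1+4\gamma)^2(1+2\gamma)^2}{1-2\gamma}\le\exp(15\gamma)\le1+\frac1{2k}\le\frac{(D+2)(D-1)}{D^2}.\]
Multiplying (\ref{eq:kappa}) by $E$, we therefore obtain
\begin{equation}\label{eq:lower}
\rho_DE\le\frac{(D+2)(D-1)}{4(D-6)}\Psi=(D-1)(\rho_D-\rho_{D-1})\Psi.
\end{equation}
Decreasing $D$ by 1 changes the term $D\Psi/\rho_D$ of $\Pi$ into $D(\Psi-\frac E{D-1})/\rho_{D-1}$. By (\ref{eq:lower}), this is not a decrease. So move 3 is available. \qed
\end{proof}

\begin{theorem}\label{thm:log}
For every $k\ge3$, there is a deterministic polynomial-time algorithm with approximation ratio $\frac k4+2\ln k+5$ for the $k$-Set Packing problem, and more generally for Maximum Independent Set in graphs without an induced $K_{1,k+1}$.
\end{theorem}

\begin{proof}
For $k\le8$, any maximal independent set has ratio $k$, which suffices. For $k\ge9$ we run Algorithm DS. Initially $x(W)\ge(1-k^{-2})\nu$, and $x(N[v])\le k$ gives $k\Psi\ge2x(W)-x(W)$. So $\Pi\ge(1-k^{-2})\nu/\rho_k$, and $\Pi$ never decreases.

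By Lemma \ref{lem:move}, the loop ends with $W=\emptyset$ or $D=8$. In both cases $\Pi=|A|+\Psi$. Since $f(\zeta)\le2\zeta$, Lemma \ref{lem:turan} adds at least $\Psi$ vertices. Hence the ratio is at most $\rho_k/(1-k^{-2})$. As $\rho_k\le k$, this is at most
\[\rho_k+\frac2k\le\frac k4+2\ln(k-6)+5+\frac2k\le\frac k4+2\ln k+5.\]
This proves the theorem. \qed
\end{proof}

For $k\ge200$, this ratio is below $\frac{k+1}{3.05}$. Using Theorem \ref{thm:small} for the finitely many smaller $k$, we obtain a uniform statement.

\begin{corollary}
There is an absolute constant $\delta>0$ such that, for every $k\ge3$, the $k$-Set Packing problem has a deterministic polynomial-time algorithm with approximation ratio $\frac{k+1}{3+\delta}$.
\end{corollary}

\subsection{Weighted instances}

Lemma \ref{lem:cheap} also handles positive rational weights $w_v$, without any grouping into weight classes. Here we keep a fixed penalty, as in \cite{HM}.

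\begin{theorem}\label{thm:weighted}
For every $k\ge3$, there is a deterministic polynomial-time algorithm with approximation ratio $\frac k4+\sqrt k+4$ for the weighted $k$-Set Packing problem, and more generally for Maximum Weight Independent Set in graphs without an induced $K_{1,k+1}$.
\end{theorem}

\begin{proof}
Let $C=4+\lceil2\sqrt{k+4}\rceil$. Let $\gamma>0$ be a small constant such that $1/\gamma$ is a multiple of $k+C$, and let $L$ be as in Lemma \ref{lem:cheap}. At the price of a factor $1-\gamma$, we may assume $w_v=r_v^2$ with rational $r_v>0$. Compute an $L$-consistent $x$ which maximizes $X=\sum_vw_vx_v$, and start with $A=\emptyset$ and $W=\{v:w_vx_v\ge\gamma X/n\}$. We maintain $\zeta_v\in\{\gamma,2\gamma,\dots,1\}$ for $v\in W$, and set
\[p_v=\frac{r_vx_v\zeta_v}C,\qquad\Psi=\sum_{v\in W}\Big(2r_vp_v-\frac{Cp_v^2}{x_v}\Big)-\sum_{u,v\in W,\ u\sim v}p_up_v.\]
Initially $\zeta_v=\frac C{k+C}$. Since $r_ur_v\le\frac12(w_u+w_v)$ and $x(N[v])\le k$, the initial value of $\Psi$ is at least $\sum_{v\in W}w_vx_v/(k+C)\ge(1-\gamma)X/(k+C)$.

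Whenever possible, we change one $\zeta_v$ by $\pm\gamma$ within $[0,1]$ so that $\Psi$ increases by at least $\gamma^2w_vx_v/C$, and we remove $v$ from $W$ if $\zeta_v$ becomes 0. Such a change alters $p_v$ by $\xi=\pm\gamma r_vx_v/C$, and increases $\Psi$ by
\[2\xi\big(r_v(1-\zeta_v)-d_v\big)-\xi^2\Big(\frac C{x_v}+1\Big)\ \ge\ 2\xi\big(r_v(1-\zeta_v)-d_v\big)-2|\xi|\gamma r_v.\]
The required increase is $|\xi|\gamma r_v$. So if no such change is possible, then $|d_v-r_v(1-\zeta_v)|\le\frac32\gamma r_v$ for all $v\in W$, as in (\ref{eq:stat}).

In that situation, deleting $S$ decreases $\Psi$ by $e(S)+\sum_{v\in S}p_v(r_v(2-\zeta_v)-2d_v)$. This is at most $\cost(S)$ for $b_v=(1+2\gamma)r_v\ge d_v$. Lemma \ref{lem:cheap} applies with $s=C/4$ and $g_v=\kappa w_v$, where
\[\kappa=\Big(\frac C{4(C-4)}+\gamma\Big)(1+2\gamma)^2.\]
Thus, if $W\neq\emptyset$, we can find by enumeration a nonempty independent $T\subseteq W$ with $|T|\le L$ such that deleting $N[T]$ decreases $\Psi$ by at most $\kappa w(T)$. We add $T$ to $A$, delete $N[T]$ from $W$, and continue.

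The quantity $w(A)+\Psi/\kappa$ never decreases, and it equals $w(A)$ when $W=\emptyset$. Hence the ratio is at most $\kappa(k+C)/(1-\gamma)^2$. As $\gamma\to0$, this tends to
\[\frac{C(k+C)}{4(C-4)}=\frac{k+C+4}4+\frac{k+4}{C-4}\le\frac k4+\sqrt{k+4}+\frac94\le\frac k4+\sqrt k+\frac{13}4.\]
A sufficiently small $\gamma$ gives the theorem. \qed
\end{proof}

\section{Conclusion}

We have shown that $\frac{k+1}3$ is not the approximation threshold of the $k$-Set Packing problem for any $k\ge3$, and that the ratio $\frac k4+O(\log k)$ is achievable.

Two gaps remain. The constant $\delta_k=2^{-k^{O(k)}}$ is far too small to be of practical use, and a substantial improvement over $\frac43$ for $k=3$ is open. For large $k$, the natural target is $\frac k4+O(1)$, which we have not been able to prove. Our logarithm is the sum of a loss of order $1/D$ at each scale $D$. Most of this loss comes from the term $\theta_t/s$ in the proof of Lemma \ref{lem:cheap}, which pays for the local set $S$ itself. It is also open whether the additive term for weighted instances can be made logarithmic.

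\begin{thebibliography}{99}

\bibitem{Berman} P. Berman. A $d/2$ approximation for maximum weight independent set in $d$-claw free graphs. SWAT 2000.

\bibitem{CL} Y. H. Chan and L. C. Lau. On linear and semidefinite programming relaxations for hypergraph matching. Math. Program. 135, 2012.

\bibitem{Cygan} M. Cygan. Improved approximation for 3-dimensional matching via bounded pathwidth local search. FOCS 2013. arXiv:1304.1424.

\bibitem{CGM} M. Cygan, F. Grandoni and M. Mastrolilli. How to sell hyperedges: the hypermatching assignment problem. SODA 2013.

\bibitem{FR} P. Frankl and V. R\"odl. Near perfect coverings in graphs and hypergraphs. European J. Combin. 6, 1985.

\bibitem{FY} M. F\"urer and H. Yu. Approximating the $k$-set packing problem by local improvements. ISCO 2014. arXiv:1307.2262.

\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz and A. Schrijver. Geometric Algorithms and Combinatorial Optimization. Springer, 1988.

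\bibitem{HM} M. Hajiaghayi and D. Mittal. Settling the approximability of $k$-set packing, $k$-dimensional matching, and $k$-matroid intersection. arXiv:2612.07662, 2026.

\bibitem{Hall} M. M. Halld\'orsson. Approximating discrete collections via local improvements. SODA 1995.

\bibitem{HSS} E. Hazan, S. Safra and O. Schwartz. On the complexity of approximating $k$-set packing. Comput. Complexity 15, 2006.

\bibitem{Hu} M. Hu, J. Ma, J. Wu, A. Zhang and Y. Chen. Almost tight bound for weighted $k$-set packing. arXiv:2612.06893, 2026.

\bibitem{HS} C. A. J. Hurkens and A. Schrijver. On the size of systems of sets every $t$ of which have an SDR, with an application to the worst-case ratio of heuristics for packing problems. SIAM J. Discrete Math. 2, 1989.

\bibitem{Kahn} J. Kahn. A linear programming perspective on the Frankl--R\"odl--Pippenger theorem. Random Structures Algorithms 8, 1996.

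\bibitem{Kann} V. Kann. Maximum bounded 3-dimensional matching is MAX SNP-complete. Inform. Process. Lett. 37, 1991.

\bibitem{LST} E. Lee, O. Svensson and T. Thiery. Asymptotically optimal hardness for $k$-set packing and $k$-matroid intersection. STOC 2025.

\bibitem{MS} T. S. Motzkin and E. G. Straus. Maxima for graphs and a new proof of a theorem of Tur\'an. Canad. J. Math. 17, 1965.

\bibitem{SW} M. Sviridenko and J. Ward. Large neighborhood local search for the maximum set packing problem. ICALP 2013. arXiv:1302.4347.

\bibitem{TZ} M. Taziki and R. Zenklusen. Improved approximation for weighted $k$-set packing via a simple two-phase approach. arXiv:2611.20724, 2026.

\bibitem{WYY} C. Wang, D. Yu and W. Yu. A $(3/2+\varepsilon)$-approximation for weighted 3-set packing. arXiv:2611.28541, 2026.

\end{thebibliography}

\section*{Appendix}

This appendix verifies that the algorithms run in polynomial time for fixed $k$.

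\medskip
{\bf Running time of Algorithm FP.} Each of the $m$ calls of Algorithm LI makes at most $n$ improvements. By Theorem \ref{thm:search}, each search takes time $n^{O(kc)}$. Algorithm GR needs $O(n^2)$ values of $\Phi$, each up to an additive error $\epsilon/2$. By the proof of Lemma \ref{lem:step}, $\Phi(W)$ is the maximum of the explicit concave function $F$ over the box $[0,2]^W$. It can therefore be approximated in polynomial time by the ellipsoid method \cite{GLS}.

\medskip
{\bf Running time of Algorithm DS.} The linear program has size $n^{O(kL)}$ and an optimal solution of polynomial bit length. The numbers $\zeta_v$ and $D$ take values in a fixed finite set, so bit lengths stay polynomial. An available move is found by testing $n^{O(L)}$ candidates. Move 2 occurs at most $n$ times and move 3 at most $k$ times. Move 1 increases $\Pi$ by at least $\gamma^2/(k^3n)$. As $0\le\Pi\le2n$, it occurs $O(k^5n^2)$ times.

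\medskip
{\bf Running time in the weighted case.} The same remarks on the linear program and on bit lengths apply. There are at most $n$ selections. The quantity $w(A)+\Psi/\kappa$ is always $O(X)$, and each change of a coordinate increases it by at least $\gamma^3X/(\kappa Cn)$. Hence there are $O(n)$ such changes for fixed $k$.

\end{document}
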